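# Strong edge colouring is hard to approximate within $n^{1-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *strong edge colouring* partitions the edges of a graph into induced matchings. The least number of colours is the *strong chromatic index* $\chi'_s$. In an $n$-vertex graph of maximum degree $\Delta$, greedy colouring uses at most $2\Delta^2$ colours, and at least $\Delta$ are necessary. Its approximation ratio is therefore at most $2\Delta\le 2n$. We show that the exponent cannot be improved.

### Previous results

Mahdian [13] proved that the problem is NP-hard. Chalermsook, Laekhanukit and Nanongkai [4] proved hardness of approximation within $n^{1/3-\varepsilon}$, leaving open the gap between the exponents $1/3$ and $1$.

Our proof also applies to Maximum Balanced Biclique and Maximum Edge Biclique. For these, hardness within $n^{\gamma}$ for *some* $\gamma>0$ is known if NP has no randomized subexponential algorithms [2, 11]. Hardness within $n^{1-\varepsilon}$ was known under a strong form of the Unique Games Conjecture for the balanced version [3], and under the Small Set Expansion Hypothesis for both [14].

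These are the best results I know of. I am citing from memory and could not search the literature.

### New results

Let $\varepsilon>0$ be any constant.

**Theorem 1.** Under the randomized Exponential Time Hypothesis (ETH), no randomized polynomial-time algorithm approximates $\chi'_s$ within $n^{1-\varepsilon}$, even on bipartite graphs.

**Theorem 2.** Unless NP = ZPP, no polynomial-time algorithm approximates $\chi'_s$ within $\Delta^{1-\varepsilon}$, or within $n^{1/2-\varepsilon}$, even on bipartite graphs. Here $\Delta$ is the maximum degree of the input.

**Theorem 3.** Under the randomized ETH, no randomized polynomial-time algorithm approximates Maximum Balanced Biclique or Maximum Edge Biclique within $n^{1-\varepsilon}$.

The exponents in Theorems 1 and 3, and that of $\Delta$ in Theorem 2, are optimal. I do not prove Theorems 1 and 3 from P ≠ NP alone.

### Relation to the source paper

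Katsikarelis, Lampis and Paschos [10] realise a hard conflict relation as a *distance* relation in a graph whose degree is a root of the number of conflicts. They spread each vertex over a gadget, then add a random overlay that enforces the conflicts at a cost of only $\Delta^\varepsilon$.

Our construction is similar in outline, realising about $\Delta^2$ conflicts per edge with degree $\Delta$. Colouring adds an obstacle: the edges that transmit conflicts must themselves be coloured cheaply. We therefore use random copies of a Ruzsa–Szemerédi graph (Sections 2 and 3). Replacing each vertex by a gadget, as in [10], then gives Theorem 2 (Section 4). Theorems 1 and 3 need a further ingredient, a new dense starting instance (Sections 5 and 6).

### Results used without proof

**(FK)** [6, 18]. For every $\delta>0$, it is NP-hard to distinguish $P$-vertex graphs with $\chi\le P^\delta$ from those with $\alpha\le P^\delta$.

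A *Label Cover* instance is a bipartite multigraph with a possibly partial map $\pi_e:\Sigma\to\Sigma'$ on each edge $e=uv$, where $u$ is the left endpoint. A labelling $\lambda$ satisfies $e$ if $\pi_e(\lambda(u))=\lambda(v)$.

**(MR)** [16]; see also [15]. For every constant $\theta>0$, 3SAT formulas of size $N$ reduce in polynomial time to biregular Label Cover instances of size $N^{1+o(1)}$, with degrees and alphabets bounded in terms of $\theta$. Satisfiable formulas give satisfiable instances. For unsatisfiable formulas, every labelling satisfies at most a $\theta$ fraction of the edges.

By the sparsification lemma [9], the randomized ETH excludes randomized $2^{o(N)}$-time algorithms for formulas of size $N$.

We also use the inequalities of Chernoff, McDiarmid and Maclaurin, and Turán's theorem in this form: a graph or digraph on $s$ vertices with independence number at most $a$ has at least $s^2/(2a)-s/2$ edges.

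## 2. Patterns and overlays

A *pattern* is a pair $R,F\subseteq X\times Y$, viewed as two bipartite graphs. A *rectangle* is a set $A\times B\subseteq X\times Y$.

For a matching $M=\{x_py_p\}\subseteq R$, the *conflict digraph* has an arc $p\to q$ whenever $p\ne q$ and $x_py_q\in F$. Define:

- $\nu(R,F)$, the largest size of a matching in $R$ with no conflict;
- $\operatorname{cov}(R,F)$, the least number of rectangles disjoint from $F$ that cover $R$, or $\infty$ if there is no such cover.

Every conflict digraph has independence number at most $\nu(R,F)$. Shrinking $R$ cannot increase $\nu$.

**Proposition 4 (realisation).** Fix $\varepsilon\in(0,1)$ and let $\Delta$ be sufficiently large. Suppose that $|X|,|Y|\le\Delta^2$, that $R\neq\emptyset$, and that $R\cup F$ has maximum degree at most $\Delta$. In randomized polynomial time one can construct a graph $\Gamma\subseteq R\cup F$ such that:

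1. always, $\chi'_s(\Gamma)\le \operatorname{cov}(R,F)\,\Delta^{1+\varepsilon}$;
2. with probability $1-o(1)$, $\displaystyle \chi'_s(\Gamma)\ge \frac{|R|}{\nu(R,F)\,\Delta^{\varepsilon}}$.

We keep these hypotheses through Section 3. In particular, $R$ has at most $\Delta^{3t}$ matchings of size $t$.

### 2.1 A dense graph that is cheap to colour

This is a variant of the construction of Alon, Moitra and Sudakov [1].

**Lemma 5.** For fixed $h$ and large $\Delta$, there is a bipartite graph $H\subseteq\Omega\times\Omega$ with $\Delta\le|\Omega|\le2^h\Delta$, density at least $\Delta^{-3/h}$, and $\chi'_s(H)\le\Delta^{1+3/h}$.

*Proof.* Let $b=\lceil\Delta^{1/h}\rceil$ and $\Omega=[b]^h$. Join $u$ to $v$ when $\langle u,v\rangle=r$, where $r$ is the most frequent inner product. The density is at least $1/(hb^2)\ge\Delta^{-3/h}$.

Colour $uv$ by $(u-v,\|u\|^2)$. This uses at most $(2b)^hhb^2\le\Delta^{1+3/h}$ colours. If distinct edges $uv,u'v'$ share a colour, then $u\ne u'$, $\|u\|=\|u'\|$ and $v'=v+u'-u$. Hence
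$$\langle u,v'\rangle=r+\langle u,u'\rangle-\|u\|^2<r.$$
Symmetrically $\langle u',v\rangle<r$, so each colour class is an induced matching. ∎

### 2.2 Random overlays preserve conflicts

Let $H\subseteq\Omega\times\Omega$ be any bipartite graph. A *random overlay* $H^*\subseteq X\times Y$ of $H$ is obtained by giving every vertex an independent uniform label in $\Omega$, and keeping the pairs whose labels form an edge of $H$.

The next proof is an adaptive exposure argument in the spirit of Kleitman and Winston [12].

**Lemma 6.** Let $\nu(R,F)\le a$, and let $M\subseteq R$ be a matching whose size $t$ is a positive multiple of 4. Then
$$\Pr[M\subseteq H^*\text{ and }M\text{ has no conflict in }F\cap H^*]\le(288a/t)^{t/8}.$$

*Proof.* Put $m=|\Omega|$. Arcs refer to the conflict digraph of $M$ with respect to $F$. The label pairs $(\phi_p,\psi_p)$ of the edges of $M$ are independent and uniform. We reveal $t/2$ of them in an adaptive order.

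At any stage, let $W$ be the set of unrevealed indices, so $|W|\ge t/2$. For all $p$, and all $q\in W$, define
$$A_p=\{\phi:(\phi,\psi_{q'})\notin H\text{ for every revealed }q'\text{ with }p\to q'\},$$
$$B_q=\Big\{\psi:\sum_{p:\,p\to q}|A_p\cap N_H(\psi)|\le4m\Big\}.$$

For $(\phi,\psi)\in H$, let $I(\phi,\psi)=\{p\in W:\phi\in A_p,\ \psi\in B_p\}$. An arc $p\to q$ inside this set has $\psi\in B_q$ and $\phi\in A_p\cap N_H(\psi)$. So the number of arcs inside these sets, summed over all $(\phi,\psi)\in H$, is at most $4m^2|W|$. Turán's theorem gives
$$\sum_{(\phi,\psi)\in H}|I(\phi,\psi)|^2\le a\big(8m^2|W|+m^2|W|\big)=9am^2|W|.$$
By Cauchy–Schwarz,
$$\sum_{q\in W}|H\cap(A_q\times B_q)|=\sum_{(\phi,\psi)\in H}|I(\phi,\psi)|\le3m^2\sqrt{a|W|}.$$
Thus some $q\in W$ has $|H\cap(A_q\times B_q)|\le\mu m^2$, where $\mu=\sqrt{18a/t}$. Reveal this index next. Call the step *rare* if its label pair lies in $H\cap(A_q\times B_q)$. Given the past, a step is rare with probability at most $\mu$.

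On the event in the lemma, every step has $(\phi_q,\psi_q)\in H$ and $\phi_q\in A_q$. A step that is not rare therefore has $\psi_q\notin B_q$, and decreases $\sum_p|A_p|$ by more than $4m$. This sum starts at $tm$ and never increases, so at least $t/4$ of the $t/2$ steps are rare. That has probability at most $2^{t/2}\mu^{t/4}=(288a/t)^{t/8}$. ∎

**Corollary 7.** Fix $d$. Suppose $a\ge1$ and $\nu(R,F_i)\le a$ for $i=1,\dots,d$. Let $H_1^*,\dots,H_d^*$ be independent random overlays. With probability at least $1-\Delta^{-4}$,
$$\nu\Big(R\cap\bigcap_iH_i^*,\ \bigcup_i(F_i\cap H_i^*)\Big)\le a\Delta^{33/d}.$$

*Proof.* Choose a multiple $t$ of 4 with $288a\Delta^{32/d}\le t\le a\Delta^{33/d}$. By Lemma 6 and independence, a fixed $t$-matching survives without a conflict with probability at most $\Delta^{-4t}$. Take a union bound over at most $\Delta^{3t}$ matchings. ∎

### 2.3 Selectors

The different overlays must not interfere when we colour them. We separate them with the following device.

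Put $w=\lceil800\ln\Delta\rceil$ and $L=w^2$. Give every vertex an independent uniform word in $[L]^w$. The *selector* $U\subseteq X\times Y$ consists of the pairs whose words agree in some position. It has three immediate properties:

- $U$ is a union of $w^3$ rectangles.
- Each pair lies in $U$ with probability at most $1/w$.
- The complement of $U$ is a random overlay, with label set $[L]^w$.

**Lemma 8.** If $\nu(R,F)\le a$ for a positive integer $a$, then $\nu(R,F\cap U)\le4La$ with probability at least $1-\Delta^{-4}$.

*Proof.* Fix a matching in $R$ of size $t=4La$. In its conflict digraph, take a maximal set $D$ of arcs with all indegrees and outdegrees at most $L$.

Consider the vertices whose indegree and outdegree in $D$ are both below $L$. By maximality, all conflicts between them belong to $D$. They therefore induce a $2L$-colourable conflict graph, so there are at most $2La=t/2$ of them. It follows that $|D|\ge Lt/4$.

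Fix one position of the words. Let $N_q$ be the number of distinct symbols in that position among the vertices $x_p$ with $p\to q$ in $D$. If $q$ has indegree $d\le L$, then $\mathbb E N_q\ge d-\binom d2/L\ge d/2$. Hence $\mathbb E\sum_qN_q\ge Lt/8$.

Changing one symbol changes this sum by at most $L$. McDiarmid's inequality gives
$$\Pr\Big[\sum_qN_q<Lt/16\Big]\le e^{-t/128}.$$
Outside this event, the independent symbols of the vertices $y_q$ avoid all agreements along $D$ with probability $\prod_q(1-N_q/L)\le e^{-t/16}$.

So one position produces no conflict with probability at most $e^{-t/128}+e^{-t/16}\le e^{-t/200}$. All $w$ positions fail with probability at most $\Delta^{-4t}$. A union bound over the matchings finishes the proof. ∎

## 3. Proof of Proposition 4

**Construction.** Let $j=\lceil100/\varepsilon\rceil$, and take $H$ from Lemma 5 with $h=3j^2$. Independently choose random overlays $H_1^*,\dots,H_j^*$ of $H$ and selectors $U_{i,l}$ for $i\in[j]$, $l\in[j^2]$. Set
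$$U_i=\bigcap_lU_{i,l},\qquad R'=R\setminus\bigcup_{i,l}U_{i,l},\qquad F_i=(F\cap U_i)\setminus\bigcup_{i'\ne i}U_{i'}.$$
The edge set of $\Gamma$ is the disjoint union of
$$E_0=R'\cap\bigcap_iH_i^*\qquad\text{and}\qquad E_i=F_i\cap H_i^*\quad(1\le i\le j).$$

Put $\kappa=\lceil\ln\Delta\rceil$. Call a trial of this construction *good* if:

- **(a)** $|E_0|\ge\frac14|R|\Delta^{-1/j}$;
- **(b)** in each overlay $H_i^*$, no vertex has more than $\kappa$ neighbours in $R\cup F$ with the same label.

Each edge of $R$ lies in $E_0$ with probability at least $(1-j^3/w)\Delta^{-1/j}\ge\frac12\Delta^{-1/j}$. Since $|E_0|\le|R|$, condition (a) holds with probability at least $\frac14\Delta^{-1/j}$. Condition (b) fails with probability at most
$$2j\Delta^2|\Omega|\binom\Delta\kappa|\Omega|^{-\kappa}\le 2j\Delta^2|\Omega|/\kappa!=\Delta^{-\omega(1)}.$$

Run $\Delta$ independent trials and output the first good one. If none is good, which has probability $o(1)$, output the edgeless graph.

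**Upper bound.** Consider a good trial, and fix a cover of $R$ by $c=\operatorname{cov}(R,F)<\infty$ rectangles disjoint from $F$. Each $U_i$ is a union of at most $w^{3j^2}$ rectangles. Give an edge of $E_i$ a preliminary colour with three components:

- the index $i$;
- a rectangle containing the edge, taken from the cover if $i=0$ and from $U_i$ otherwise;
- the colour in $H$ of its label pair, using $H_1^*$ if $i=0$ and $H_i^*$ otherwise.

Every edge of $\Gamma$ in the chosen rectangle belongs to $E_i$. For $i=0$, this is because the rectangle avoids $F$. For $i\geq1$, it is because $U_i$ avoids $R'$ and every $F_{i'}$ with $i'\ne i$.

Two distinct edges $xy,x'y'$ need different colours exactly when $xy'$ or $x'y$ is an edge. This includes the case of a shared endpoint. Suppose they have the same preliminary colour and $xy'\in\Gamma$. Then $xy'\in E_i$, so its label pair is an edge of $H$. The colour classes of $H$ are induced matchings, so $xy$ and $x'y'$ must have identical label pairs.

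Given $xy$, condition (b) now leaves at most $\kappa$ choices for $y'$, and then at most $\kappa$ for $x'$. The case $x'y\in\Gamma$ is symmetric. Each preliminary class therefore splits greedily into $2\kappa^2+1$ induced matchings, and
$$\chi'_s(\Gamma)\le(c+jw^{3j^2})\,\Delta^{1+1/j^2}(2\kappa^2+1)\le c\Delta^{1+\varepsilon}.$$

**Lower bound.** Put $a=\nu(R,F)$. Consider one trial and fix $i\in[j]$. Each application below conditions on the randomness already used.

Applying Lemma 8 a total of $j^2$ times gives $\nu(R,F\cap U_i)\le(4L)^{j^2}a$.

Next, for each $i'\ne i$ in turn, apply Corollary 7 with $d=j^2$. Use $d$ copies of the current conflict set, and take the complements of the selectors $U_{i',l}$ as the overlays. This removes $\bigcup_lU_{i',l}$ from the first component of the pattern and $U_{i'}$ from the second, at a cost of $\Delta^{33/j^2}$. Consequently
$$\nu(R',F_i)\le(4L)^{j^2}\Delta^{33/j}a\le a\Delta^{34/j}.$$

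This holds for every $i$, so Corollary 7 applied to $H_1^*,\dots,H_j^*$ gives
$$\nu(E_0,E_1\cup\dots\cup E_j)\le a\Delta^{67/j}.$$
The total failure probability is $O(\Delta^{-4})$. The bound therefore holds in all $\Delta$ trials with probability $1-o(1)$.

It follows that a colour class of $\Gamma$ contains at most $a\Delta^{67/j}$ edges of $E_0$. By (a),
$$\chi'_s(\Gamma)\ge\frac{|R|}{4a\Delta^{68/j}}\ge\frac{|R|}{a\Delta^\varepsilon}.\qquad∎$$

## 4. Vertex gadgets: proof of Theorem 2

Let $G$ be a $P$-vertex instance of (FK), with $\delta$ small. Replace each vertex $v$ by two sets $X_v,Y_v$ of size $P$, and let $R=\bigcup_vX_v\times Y_v$. Thus $|R|=P^3$.

For each ordered pair of adjacent vertices $u,v$, put each pair of $X_u\times Y_v$ into $F$ independently with probability $1/P$. By Chernoff's bound, $R\cup F$ has maximum degree at most $3P$ with probability $1-o(1)$. If so, apply Proposition 4 with $\Delta=3P$ and parameter $\delta$. Otherwise output the edgeless graph.

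**Suppose $\chi(G)\le P^\delta$.** The gadgets of a colour class span a rectangle disjoint from $F$. Hence $\operatorname{cov}(R,F)\le P^\delta$, and always $\chi'_s(\Gamma)=O(P^{1+2\delta})$.

**Suppose $\alpha(G)\le P^\delta$.** Fix a matching in $R$ of size $t=\lceil P^{1+2\delta}\rceil$. Join two of its edges when their gadgets are equal or adjacent. This graph has independence number at most $P^\delta$. By Turán's theorem it has at least $t^2/P^\delta-t$ ordered adjacent pairs, of which at most $t(P-1)$ lie within a gadget.

So at least $tP(P^\delta-1)$ distinct pairs would each create a conflict if put into $F$. The matching has no conflict with probability at most $e^{-t(P^\delta-1)}$. A union bound over $P^{3t}$ matchings gives $\nu(R,F)<t$ with probability $1-o(1)$. Therefore $\chi'_s(\Gamma)=\Omega(P^{2-3\delta})$ with probability $1-o(1)$.

The gap is $\Omega(P^{1-5\delta})$, on a graph with $2P^2$ vertices and degree at most $3P$. For small $\delta$, either approximation in Theorem 2 distinguishes the two cases, with no error in the first. This gives NP ⊆ coRP, and hence NP = ZPP. ∎

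## 5. Sets containing many subspaces

For Theorem 1 we need hard patterns in which $R$ is dense. The main tool is the following lemma. It is in the spirit of the query-efficient linearity tests of [8, 17]. We write $\langle\cdot\rangle$ for linear span.

**Lemma 9.** Let $K\ge1$ be an integer, let $\sigma=256K^2$, and let $V$ be a finite vector space over $\mathbb F_2$. Suppose $S\subseteq V$ satisfies
$$\Pr_{y\in V^\sigma}[\langle y_1,\dots,y_\sigma\rangle\subseteq S]\ge2^{-K\sigma}.$$
Then there is a subspace $Q$ of codimension less than $2K$ such that, for every $z\in Q$,
$$\Pr_{x\in V^\sigma}\big[(z+\langle x_1,\dots,x_\sigma\rangle)\cap S=\emptyset\big]\le2^{-6K\sigma}.$$

*Proof.* Let $f$ be the indicator of $V\setminus S$, with Fourier coefficients $\hat f(\chi)=\mathbb E[f\chi]$. Put
$$\tau=2^{-\sigma/8},\qquad\Lambda=\{\chi:|\hat f(\chi)|\ge\tau\},\qquad g=f-\sum_{\chi\in\Lambda}\hat f(\chi)\chi.$$
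Parseval's identity gives $|\Lambda|\le\tau^{-2}$ and $\sum_{\chi\in\Lambda}|\hat f(\chi)|\le1/\tau$. Thus
$$\|g\|_2\le1,\qquad\|\hat g\|_\infty\le\tau,\qquad\|g\|_\infty\le2/\tau.$$
For $c\in\mathbb F_2^\sigma$ write $c\cdot y=\sum_ic_iy_i$, and let $Z(y)=\mathbb E_c\,g(c\cdot y)$.

**Step 1: $Z$ is almost always small.** Let $\ell=\sigma/2$, which is even. Fix $c^1,\dots,c^\ell\in\mathbb F_2^\sigma$ of rank $\ell-d$. We claim that
$$\Big|\mathbb E_y\prod_{i=1}^\ell g(c^i\cdot y)\Big|\le\tau^\ell(2\tau^{-3})^d.\tag{1}$$

Reorder so that the first $\ell-d$ vectors are independent. Then $z_i=c^i\cdot y$, for $i\le\ell-d$, are independent and uniform in $V$. The other $d$ vectors $c^i$ span a space of some dimension $d'\le d$. The product of their factors can be written as $\Phi(Bz)$, where $B$ is a binary $d'\times(\ell-d)$ matrix of rank $d'$, and $\Phi:V^{d'}\to\mathbb R$ satisfies $|\Phi|\le(2/\tau)^d$.

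Expand $\Phi$ in characters, writing the dual group additively. By Cauchy–Schwarz, the left side of (1) is
$$\Big|\sum_{\xi\in\hat V^{d'}}\hat\Phi(\xi)\prod_{i\le\ell-d}\hat g\big((B^{\mathsf T}\xi)_i\big)\Big|
\le(2/\tau)^d\Big(\sum_\xi\prod_{i\le\ell-d}\hat g\big((B^{\mathsf T}\xi)_i\big)^2\Big)^{1/2}.$$
Choose $d'$ independent columns of $B$. The corresponding coordinates of $B^{\mathsf T}\xi$ range bijectively over $\hat V^{d'}$, so the product of their factors sums to $\|g\|_2^{2d'}\le1$. There are at least $\ell-2d$ other factors, each at most $\tau^2$. This proves (1).

Now choose $c^1,\dots,c^\ell$ at random, one at a time. Each lies in the span of its predecessors with conditional probability at most $2^{\ell-\sigma}=\tau^4$, and $d$ counts how often this happens. Hence
$$\mathbb E Z^\ell\le\tau^\ell(1+\tau^4\cdot2\tau^{-3})^\ell\le(2\tau)^\ell.$$
By Markov's inequality,
$$\Pr[|Z|>2\sqrt\tau]\le\tau^{\ell/2}=2^{-8K^2\sigma}.\tag{2}$$

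**Step 2: $S$ almost contains a large subspace.** Let $\Lambda_y$ be the set of characters in $\Lambda$ that are trivial on all $y_i$. The probability that $\Lambda_y$ contains $2K$ independent characters is at most
$$(|\Lambda|2^{-\sigma})^{2K}\le2^{-3K\sigma/2}.\tag{3}$$

The bounds (2) and (3) sum to less than $2^{-K\sigma}$. So there is a tuple $y$ whose span lies in $S$, with $|Z(y)|\le2\sqrt\tau$, such that the span $G$ of $\Lambda_y$ has dimension less than $2K$. For this tuple,
$$0=\mathbb E_cf(c\cdot y)=\sum_{\chi\in\Lambda_y}\hat f(\chi)+Z(y).$$
Let $Q=G^\perp$. Since $G\cap\Lambda=\Lambda_y$,
$$\frac{|Q\setminus S|}{|Q|}=\sum_{\chi\in G}\hat f(\chi)\le2\sqrt\tau+2^{2K}\tau\le3\cdot2^{-16K^2}.$$

**Step 3: random translates hit $S$.** Fix $z\in Q$, and split $x_1,\dots,x_\sigma$ into groups of size $2K$. As $Q$ has codimension less than $2K$, each group has a nonempty subset whose sum lies in $Q$. If $z+\langle x\rangle$ misses $S$, that sum lies in $z+(Q\setminus S)$.

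Each nonempty subset sum is uniform in $V$. So a given group has a subset sum of this kind with probability at most $2^{2K}\cdot3\cdot2^{-16K^2}\le2^{-12K^2}$. The $\sigma/(2K)$ groups are independent, which gives the bound $2^{-6K\sigma}$. ∎

## 6. Dense hard patterns

**Proposition 10.** Fix a positive integer $C$. There is a randomized reduction from 3SAT formulas of size $N$ to patterns with $|X|=|Y|=n=2^{N^{3/4+o(1)}}$, running in time polynomial in $n$, such that with probability $1-o(1)$:

1. $|R|\ge n^2/2$;
2. if the formula is satisfiable, then $\operatorname{cov}(R,F)\le n^{4/C}$;
3. otherwise, every rectangle $A\times B$ disjoint from $F$ has $\min(|A|,|B|)<n^{2/C}$.

The construction is a sampled consistency graph in the style of [5]. Adding free random bits to obtain a cover follows Feige and Kilian [6]. Subexponential reductions to biclique were used earlier in [7, 11].

### 6.1 Tests

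Apply (MR) with $\theta=2^{-C-2}$. By taking disjoint copies, assume that the instance has at least $N$ left vertices.

An *extended label* of a left vertex $u$ is a label $a\in\Sigma$ together with one bit $b_e$ for each edge $e$ at $u$. Introduce an $\mathbb F_2$-variable $\omega_{u,\alpha}$ for each extended label $\alpha$ of $u$. Each $u$ has a constant number of variables. Their total number is $P=N^{1+o(1)}$, and there are $\Theta(P)$ right vertices.

For a right vertex $v$ and a function $h:\Sigma'\to\{0,1\}$, the *test* $(v,h)$ imposes the following equations for every edge $e=uv$:

- $\sum_\alpha\omega_{u,\alpha}=1$;
- $\omega_{u,\alpha}=0$ for each $\alpha=(a,b)$ such that $\pi_e(a)$ is undefined or $h(\pi_e(a))\ne b_e$.

Each equation involves the variables of only one left vertex.

**Satisfiable case.** Let $\lambda$ be a satisfying labelling. Given a bit $\beta_v$ for each right vertex, extend $\lambda(u)$ by setting $b_e=\beta_v$ for $e=uv$. Let $\omega^\beta$ be the indicator vector of these extended labels. Then
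$$\omega^\beta\text{ passes }(v,h)\iff\beta_v=h(\lambda(v)).\tag{4}$$

**Unsatisfiable case.** Fix any assignment $\omega$, and let $p_v=\Pr_h[\omega\text{ passes }(v,h)]$. For each $u$, choose an extended label whose variable equals 1, or an arbitrary one if none does. Call its first component $a_u$.

Suppose $p_v>0$. Then the values $\pi_e(a_u)$ on the edges at $v$ are all defined; say $d$ of them are distinct. Passing the test prescribes $h$ on these values, so $p_v\le2^{-d}\le1/d$. Labelling $v$ with the most frequent value satisfies at least a $1/d$ fraction of its edges. By regularity and (MR),
$$\mathbb E_v\,p_v\le\theta.\tag{5}$$

### 6.2 The pattern

Set
$$k=\lceil P^{1/4}\rceil,\qquad K=Ck,\qquad\sigma=256K^2,\qquad T=k\sigma,\qquad n=2^{K\sigma}=2^{CT}.$$
Then $T=\Theta(P^{3/4})$, which for large $N$ is less than the number of right vertices.

Distribute the left vertices evenly among $k$ *blocks*. Each block has at most $2k^3\le T/2$ variables. Add *dummy variables* until each block has exactly $T$.

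Let $V_i$ be the space of affine forms in the variables of block $i$. It has size $2^{T+1}$ and contains the constant form $\mathbf 1$. We identify a form with the equation saying that it vanishes. A subspace of $V_i$ has a solution exactly when it does not contain $\mathbf1$.

Define two distributions on systems of equations.

- A *$Y$-system* consists of $\sigma$ independent uniform forms from each $V_i$.
- An *$X$-system* also has $\sigma$ independent uniform forms from each $V_i$. Independently, it has $T$ tests, on a uniformly random set of $T$ distinct right vertices, with independent uniform functions $h$.

For a system $s$, let $L_i(s)\subseteq V_i$ be the span of its equations in block $i$.

Let $X$ and $Y$ each consist of $n$ independent samples from the corresponding distribution, with repeated samples treated as different vertices. Define:

- $xy\in F$ if $x$ and $y$ have no common solution, that is, if $\mathbf1\in L_i(x)+L_i(y)$ for some $i$;
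- $xy\in R$ if, in every block, the coefficient vectors on the dummy variables of the $2\sigma$ random forms of $x$ and $y$ are linearly independent.

Both relations are computed by Gaussian elimination. A pair fails to lie in $R$ with probability at most $k2^{2\sigma-T/2}=o(1)$. Markov's inequality proves part 1.

### 6.3 Completeness

Suppose the formula is satisfiable. Take $\omega^\beta$ with $\beta$ uniform, and give the dummy variables independent uniform values.

Fix $xy\in R$. By (4), the $T$ tests of $x$ pass with probability $2^{-T}$. Given $\beta$, the $2k\sigma=2T$ random forms vanish with probability $2^{-2T}$, by the definition of $R$. So the assignment solves both systems with probability $2^{-3T}$.

Among $2^{4T}$ independent assignments of this kind, none solves both systems with probability at most $\exp(-2^T)<n^{-2}$. Hence some list of $2^{4T}=n^{4/C}$ assignments contains a common solution for every pair in $R$. The systems solved by any one assignment form a rectangle disjoint from $F$. This proves part 2.

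### 6.4 Soundness

Suppose the formula is unsatisfiable. For a tuple $\mathbf S=(S_1,\dots,S_k)$ with $S_i\subseteq V_i$, define
$$\mathcal A(\mathbf S)=\{x:(\mathbf1+L_i(x))\cap S_i=\emptyset\text{ for all }i\},$$
$$\mathcal B(\mathbf S)=\{y:L_i(y)\subseteq S_i\text{ for all }i\}.$$
Every rectangle $A\times B$ disjoint from $F$ lies in some $\mathcal A(\mathbf S)\times\mathcal B(\mathbf S)$: take $S_i=\bigcup_{y\in B}L_i(y)$.

**Claim.** For every $\mathbf S$, at least one of $\mathcal A(\mathbf S)$ and $\mathcal B(\mathbf S)$ has probability at most $1/n$ under its distribution.

*Proof.* Suppose $\Pr[\mathcal B(\mathbf S)]>1/n=2^{-K\sigma}$. Then Lemma 9 applies to each $S_i$ and gives a subspace $Q_i\subseteq V_i$.

Draw an $X$-system $x$, and let $W_i$ be the span of its test equations in block $i$. We bound the probability that $x\in\mathcal A(\mathbf S)$ in two cases.

*Case 1: $\mathbf1\notin W_i+Q_i$ for every $i$.* Then some assignment solves all the $Q_i$ and passes all the tests of $x$. Each $Q_i$ has at most $2^{2K}$ solutions, because distinct solutions give distinct linear functionals on $V_i/Q_i$. So there are at most $2^{2Kk}\le2^T$ candidate assignments, and they depend only on $\mathbf S$.

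By (5) and Maclaurin's inequality, a fixed assignment passes all $T$ tests with probability
$$\mathbb E_{|J|=T}\prod_{v\in J}p_v\le(\mathbb E_vp_v)^T\le\theta^T.$$
Case 1 therefore has probability at most $(2\theta)^T=2^{-T}/n$.

*Case 2: $\mathbf1\in W_i+Q_i$ for some $i$.* Condition on the tests, fix such an $i$, and choose $z\in Q_i\cap(\mathbf1+W_i)$. The set $\mathbf1+L_i(x)$ contains $z$ plus the span of the $\sigma$ random forms of $x$ in block $i$. By Lemma 9, it misses $S_i$ with probability at most $n^{-6}$.

Thus $\Pr[\mathcal A(\mathbf S)]\le2^{-T}/n+n^{-6}\le1/n$. ∎

Put $a=2^{2T}=n^{2/C}$. A set of probability at most $1/n$ receives at least $a$ of $n$ independent samples with probability at most $\binom na n^{-a}\le1/a!\le2^{-a}$.

There are $2^{k2^{T+1}}=2^{o(a)}$ tuples $\mathbf S$. So with probability $1-o(1)$, for every $\mathbf S$, the set supplied by the claim contains fewer than $a$ samples. This proves part 3, and with it Proposition 10. ∎

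## 7. Proofs of Theorems 1 and 3

Apply Proposition 10 with $C$ large, and put $\delta=4/C$. All statements below hold with probability $1-o(1)$.

**Theorem 1.** In the unsatisfiable case, consider a matching in $R$ of size $t$ with no conflict. Split it into two halves. The $X$-endpoints of one half and the $Y$-endpoints of the other span a rectangle disjoint from $F$. Hence $\lfloor t/2\rfloor<n^{\delta/2}$, and so $\nu(R,F)\le n^\delta$.

Apply Proposition 4 with $\Delta=n$ and parameter $\delta$. The resulting bipartite graph $\Gamma$ has $2n$ vertices, and
$$\text{satisfiable}\ \Longrightarrow\ \chi'_s(\Gamma)\le n^{1+2\delta},\qquad
\text{unsatisfiable}\ \Longrightarrow\ \chi'_s(\Gamma)\ge\tfrac12n^{2-2\delta}.$$
If $4\delta<\varepsilon$, a $(2n)^{1-\varepsilon}$-approximation distinguishes the two cases. It would decide 3SAT in randomized time $n^{O(1)}=2^{N^{3/4+o(1)}}$, contradicting the randomized ETH. ∎

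**Theorem 3.** Use the bipartite graph $(X\times Y)\setminus F$.

In the satisfiable case, some rectangle of the cover contains at least $n^{2-\delta}/2$ pairs. It is a biclique, and each of its sides has at least $n^{1-\delta}/2$ vertices.

In the unsatisfiable case, every biclique has a side with fewer than $n^\delta$ vertices, and hence fewer than $n^{1+\delta}$ edges.

Both objectives therefore have a gap of at least $n^{1-2\delta}/2$, and the same contradiction follows. ∎
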